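\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Pr{\mathbb{P}}
\def\Ex{\mathbb{E}}
\def\cR{\mathcal{R}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}

\begin{document}

\title{Plurality wins in zero-temperature Potts dynamics on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the zero-temperature dynamics of the $q$-state Potts model, each vertex of $\Z^d$ repeatedly adopts a most common colour among its neighbours. Suppose that the initial colours are independent, that one colour has density $p$, and that the others share the remainder equally. Let $p_c(\Z^d,q)$ be the density above which the first colour almost surely takes over the lattice. Comparison with the Ising model gives only $p_c(\Z^d,q) \le 1/2 + o(1)$ as $d \to \infty$. We prove that $p_c(\Z^d,q) = (1+o(1))/q$, uniformly for $q \le d^{1-\alpha}$, for any $\alpha > 0$. For fixed $q$ and arbitrary initial densities, we show that a lead of $d^{-1/2-\eta}$ over the other colours is enough, for some $\eta = \eta(q) > 0$.
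\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The ferromagnetic Potts model is the basic lattice model of a system with several competing ordered phases. Its zero-temperature dynamics is a standard description of grain growth~\cite{ASGS}, and the same rule is used in network analysis under the name of label propagation~\cite{RAK}. One expects a phase which starts with a lead to take over the whole lattice. When there are three or more phases, however, this has to our knowledge been proved on $\Z^d$ only if the leading phase starts with more than half of the vertices. In this paper we shall show that in high dimensions a plurality is enough, even one too small for a vertex to detect by looking at its neighbours.

Let us define the model. Each vertex $x \in \Z^d$ has a colour $\sigma_t(x) \in [q] = \{1,\ldots,q\}$ at time $t \ge 0$, and carries an independent Poisson clock of rate one. When its clock rings, $x$ takes the colour which is most common among its $2d$ neighbours; if several colours are tied, it chooses one of them uniformly at random. The initial colours are independent, with $\Pr(\sigma_0(x) = i) = p_i$. We call
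$$\gamma \; := \; p_1 \,-\, \max_{j \ge 2} p_j$$
the \emph{lead} of colour $1$. The process \emph{fixates at colour $1$} if every vertex has colour $1$ at all sufficiently large times, where `sufficiently large' may depend on the vertex.

The simplest biased starting state has $p_1 = p$ and $p_2 = \dots = p_q$. Writing $\Pr_p$ for the corresponding law, set
$$p_c(\Z^d,q) \; := \; \inf\big\{ p \,:\, \Pr_{p'}( \textup{fixation at colour } 1 ) = 1 \textup{ for every } p' \in [p,1] \big\}.$$
We quantify over $p'$ because the dynamics is not monotone when $q \ge 3$. At $p = 1/q$ the colours are symmetric, so $p_c(\Z^d,q) \ge 1/q$. When $d = 1$ the process is a voter model (see for example~\cite{DHP}), so densities are conserved and $p_c(\Z,q) = 1$. In higher dimensions the natural question is whether symmetry is the only obstruction.

\begin{prob}\label{main:prob}
Is it true that $p_c(\Z^d,q) = 1/q$ for $d \ge 2$? Is this at least true in the limit $d \to \infty$?
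\end{prob}

For $q = 2$, the Ising model, a positive answer to the first question is a well-known conjecture. Fontes, Schonmann and Sidoravicius~\cite{FSS} proved that $p_c(\Z^d,2) < 1$ for every $d \ge 2$. Morris~\cite{Morris} answered the second question for $q = 2$, by showing that $p_c(\Z^d,2) \le 1/2 + O(\sqrt{(\log d)/d})$. Related results at positive temperature were obtained by Caputo and Martinelli~\cite{CM} on trees, and by Gheissari and Sly~\cite{GS} on $\Z^2$.

For $q \ge 3$, rigorous work on ordering from a biased state has concentrated on other graphs. Blanca, Gheissari and Zhang~\cite{BGZ} studied the complete graph. Gheissari, Sly and Sohn~\cite{GSS}, and then Li and Sly~\cite{LS}, proved that at low temperature a sufficiently biased state on a random regular graph rapidly approaches the corresponding ordered phase. These graphs are expanders, whereas $\Z^d$ initially contains arbitrarily large monochromatic cubes, whose boundaries are negligible compared with their volumes. For simulations on the square lattice, see~\cite{OKR}.

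The only upper bound on $p_c(\Z^d,q)$ of which we are aware comes from merging the colours $2,\ldots,q$ into a single opponent. This gives $p_c(\Z^d,q) \le p_c(\Z^d,2)$ (see Lemma~\ref{compare}), and so it says nothing below density $1/2$. We shall answer the second question in Problem~\ref{main:prob} for every $q$, and even when the number of colours grows almost as fast as the dimension.

\begin{thm}\label{main}
For every $\alpha \in (0,1)$,
$$q \cdot p_c(\Z^d,q) \; \to \; 1$$
as $d \to \infty$, uniformly over $2 \le q \le d^{1-\alpha}$. In particular, $p_c(\Z^d,q) \to 1/q$ for each fixed $q$.
\end{thm}

In fact we shall prove two more precise statements, both for arbitrary initial densities. The first places no restriction on the number of colours.

\begin{thm}\label{many}
For every $\alpha \in (0,1)$ there exist $C$ and $d_0$ such that the following holds for all $d \ge d_0$ and $q \ge 2$. If
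$$\gamma \; \ge \; \max\left\{ C \sqrt{\frac{p_1 \log d}{d}}, \; d^{-1+\alpha} \right\},$$
then the process almost surely fixates at colour $1$.
\end{thm}

Under this hypothesis, almost every vertex sees colour $1$ in the lead from the start. The second statement goes below the scale $d^{-1/2}$ of the fluctuations in a neighbourhood. With a lead of that size, a vertex may initially be about as likely to favour any other colour as it is to favour colour $1$.

\begin{thm}\label{small}
For every $q \ge 2$ there exist $\eta > 0$ and $d_0$ such that the following holds for all $d \ge d_0$. If
$$\gamma \; \ge \; d^{-1/2-\eta},$$
then the process almost surely fixates at colour $1$. In particular,
$$\frac{1}{q} \; \le \; p_c(\Z^d,q) \; \le \; \frac{1}{q} \,+\, d^{-1/2-\eta}.$$
\end{thm}

We remark that our methods need $d$ to be large. They do not answer the first question in Problem~\ref{main:prob} in any fixed dimension, and we do not expect the exponent in Theorem~\ref{small} to be optimal.

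The proof confines the vertices which may misbehave to the closure of a sparse set under bootstrap percolation. It then shows that large blocks become monochromatic with overwhelming probability, and finishes with the multi-scale theorem of~\cite{FSS}. This block scheme is due to Morris~\cite{Morris}, and the method for controlling the closure is due to Balogh, Bollob\'as and Morris~\cite{BBM}. The new ingredients concern the beginning of the process, when colour $1$ may be in a minority and no monotonicity is available. For Theorem~\ref{small} we shall follow an unstable mean-field evolution for long enough to amplify the lead, and show that the errors of this approximation are themselves confined by a bootstrap process.

Section~\ref{tools} collects our tools and outlines the argument. In Section~\ref{early} we control the beginning of the process, and in Section~\ref{late} we show that most blocks are monochromatic at time $O(d^4)$. The three theorems are deduced in Section~\ref{finish}.

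\section{Bootstrap percolation}\label{tools}

Throughout the paper $D = 2d$, distances are graph distances unless stated otherwise, and $\Gamma(x)$ is the set of neighbours of $x$. A ball of radius $r$ contains at most $(3d)^r$ vertices. We write $n_i(x,t)$ for the number of neighbours of $x$ which have colour $i$ at time $t$, and $N_i(x) = n_i(x,0)$.

A \emph{ring} is a pair $(x,t)$ such that the clock of $x$ rings at time $t$. We attach to each ring an independent uniform mark $U \in (0,1)$. If $r$ colours are tied for first place, then the vertex takes the $\lceil rU \rceil$-th smallest of them. Almost surely the colour of a vertex at a given time depends on only finitely many rings, so this defines the process, and we may argue by induction over rings.

We first record the comparison with two colours.

\begin{lemma}\label{compare}
Let $\sigma$ be a $q$-colour process and $\tau$ a two-colour process, driven by the same rings and marks from time $t_0$ onwards. If $\{\tau_t = 1\} \subset \{\sigma_t = 1\}$ for $t = t_0$, then this holds for every $t \ge t_0$.
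\end{lemma}

\begin{proof}
Suppose that the inclusion holds on $\Gamma(x)$ just before a ring at $x$, and that $\tau$ gives $x$ colour $1$. If more than $d$ neighbours have colour $1$ in $\sigma$, then $\sigma$ does the same. Otherwise exactly $d$ neighbours have colour $1$ in both processes, and $U \le 1/2$. Colour $1$ is then in first place in $\sigma$, tied with at most one other colour, so it is again chosen.
\end{proof}

We shall apply this lemma only at the very end, together with the following quantitative form of the theorem of~\cite{FSS}. By a \emph{block} we mean one of the cubes $Lz + [L]^d$, where $z \in \Z^d$. Two blocks \emph{touch} if their indices $z$ differ by at most one in every coordinate.

\begin{thm}[Fontes, Schonmann and Sidoravicius; see {\cite[Theorem~2]{Morris}}]\label{FSSthm}
There is a constant $\eps_0 > 0$ such that the following holds for all $d \ge 2$ and $L \in \N$. Give each block a single random colour from $\{1,2\}$. Suppose that every block receives colour $1$ with the same probability, which is greater than
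$$1 \,-\, \eps_0 (2L)^{-d^2},$$
and that the colours of any finite family of blocks, no two of which touch, are independent. Then the two-colour process started from this state almost surely fixates at colour $1$.
\end{thm}

In~\cite{Morris} this is stated as a bound on an infimum. The form above follows by independently recolouring some of the blocks with colour $2$, and using Lemma~\ref{compare}.

In \emph{$m$-neighbour bootstrap percolation}, a set $X$ of vertices is initially infected, and a vertex becomes infected once it has at least $m$ infected neighbours. For the values of $m$ that we use, a random set $X$ will typically infect all of $\Z^d$, so we can only hope to control the infection locally. We shall do so with a version of the modified process of~\cite{BBM}, in which the threshold rises at each step. Given $\mu \in \N$, set $X_0 = X$ and
\begin{equation}\label{rising}
X_{i+1} \; = \; X_i \,\cup\, \big\{ x \,:\, |\Gamma(x) \cap X_i| \ge (i+1)\mu \big\}.
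\end{equation}
A vertex which is infected late in this process needs many neighbours which were infected in the step before. The following counting argument, also used in~\cite{BBM,Morris}, turns this into a large set of witnesses.

\begin{lemma}\label{growth}
Let $A_0 = \{x\}$ and $A_1,\ldots,A_k \subset \Z^d$, and let $\mu \ge 2k$. Suppose that, for each $j < k$, every vertex of $A_j$ has at least $\mu$ neighbours in $A_{j+1}$. Then $A_k$ contains at least $(\mu/2k)^k$ vertices at distance $k$ from $x$.
\end{lemma}

\begin{proof}
Let $A_j'$ be the set of vertices of $A_j$ at distance $j$ from $x$. A vertex at distance $j$ from $x$ has at most $j$ neighbours at distance $j-1$, and its other neighbours are at distance $j+1$. Counting the edges between $A_j'$ and $A_{j+1}'$ gives $(\mu - j)|A_j'| \le (j+1)|A_{j+1}'|$. Hence $|A_{j+1}'| \ge (\mu/2k)|A_j'|$ for each $j < k$.
\end{proof}

The link between the Potts dynamics and bootstrap percolation is the following notion. Say that a set $\cR$ of rings is \emph{complete} if, whenever $(x,t) \in \cR$, every ring $(y,t')$ with $y \in \Gamma(x)$ and $t' < t$ also belongs to $\cR$.

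\begin{defn}
Let $m \in \N$ and $T \in [0,1]$. A random set $X \subset \Z^d$ is an \emph{$(m,T)$-certificate} if it has the following two properties.
\begin{itemize}
\item[(C1)] Whether $x \in X$ is determined, by a translation-invariant rule, from the initial colours and the rings up to time $1$ at the vertices within distance $2$ of $x$.
\item[(C2)] Almost surely, the following holds for every set $Y \supset X$ and every finite complete set of rings $\cR$. Suppose that each vertex $x \notin Y$ which has a ring in $\cR$ has fewer than $m$ neighbours in $Y$. Then every ring $(x,t) \in \cR$ with $x \notin Y$ and $t > T$ gives $x$ colour $1$.
\end{itemize}
\end{defn}

Informally, (C2) says that after time $T$ the wrong colour can be chosen only inside the $m$-neighbour closure of $X$. It is phrased in terms of $Y$ and $\cR$ so that it can be used inside a single block.

We can now outline the proof. If the lead is large, then we take $X$ to be the set of vertices at which colour $1$ does not start well ahead. A neighbour which switches to colour $1$ can only help, whichever colour it leaves, and this makes $X$ a certificate with $T = 0$ (Lemma~\ref{cert:many}).

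If the lead is small, then we compare the process with an \emph{ideal} one, in which each vertex pretends that its neighbourhood has changed by exactly the average amount. In the ideal process the lead grows at exponential rate of order $\sqrt{d}$ (Lemma~\ref{amplify}). The error in the comparison also grows exponentially, possibly at a faster rate, but it starts from a polynomially lower level. The lead therefore emerges from the noise first, at a time $T$ of order $(\log d)/\sqrt{d}$, except near a sparse set of vertices which again forms a certificate (Lemmas~\ref{rare} and~\ref{cert:small}).

In both cases $m$ is at least a power of $d$. Outside an event of probability $e^{-\Omega(d^4)}$, the process~\eqref{rising} then stops after a bounded number of steps throughout a block of side $d^6$. The infected set is too thin to sustain any colour other than $1$, so the block is monochromatic at time $O(d^4)$ (Lemmas~\ref{good:likely} and~\ref{good:clean}). Theorem~\ref{FSSthm} does the rest.

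\section{A coupling up to time $O\big((\log d)/\sqrt{d}\big)$}\label{early}

In this section we construct the two certificates. We start with the case of a large lead, for which no coupling is needed.

\begin{lemma}\label{cert:many}
Suppose that $\gamma \ge 1/d$, and let $m = \lceil \gamma D/8 \rceil$. Then
$$X \; = \; \Big\{ x \,:\, N_1(x) - \max_{j \ge 2} N_j(x) \le \gamma D/4 \Big\}$$
is an $(m,0)$-certificate, and
$$\Pr(x \in X) \; \le \; (5d+1) \exp\left( - \frac{\gamma^2 d}{96\, p_1} \right).$$
\end{lemma}

\begin{proof}
Property (C1) is clear. For (C2), we go through the rings of $\cR$ in order of time. Let $(x,t) \in \cR$ with $x \notin Y$. By induction, just before time $t$ each neighbour of $x$ outside $Y$ has either its initial colour or colour $1$, so these neighbours have not decreased $n_1 - n_j$ for any $j \ge 2$. Each neighbour in $Y$ has decreased it by at most $2$. Since $x \notin X$, we have $n_1 - n_j > \gamma D/4 - 2(m-1) > 0$, and so $x$ takes colour $1$.

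To bound the probability, let $p' = p_1 - \gamma/2$, and note that $p' \ge p_1/2$. Starting from singletons, partition the colours $2,\ldots,q$ into classes by repeatedly merging two classes of total density at most $p'/2$ each. In the end every class has density at most $p'$, and there are at most $2/p' + 1 \le 5d$ classes. If $x \in X$, then either $N_1(x) \le Dp_1 - \gamma D/8$, or some class appears at least $Dp' + \gamma D/8$ times in $\Gamma(x)$. By Chernoff's inequality, each of these events has probability at most $\exp\big( -(\gamma D/8)^2/(3Dp_1) \big)$, as required.
\end{proof}

For the rest of the section $q$ is fixed, $p_1$ is the largest of the densities, and $d$ is sufficiently large. Implicit constants may depend on $q$, but not on the densities. Call a colour a \emph{contender} if it belongs to
$$I \; := \; \big\{ i \in [q] \,:\, p_i \ge p_1 - d^{-1/4} \big\}.$$
We need two estimates on the multinomial distribution.

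\begin{lemma}\label{gauss}
There are constants $c_0 \in (0,1]$ and $C_0 \ge 1$, depending only on $q$, with the following property. Let $(N_1,\ldots,N_q)$ be multinomial with parameters $D$ and $(p_1,\ldots,p_q)$, and let $h \in \R^q$ satisfy $|h_i| \le d^{3/5}$ for every $i$.
\begin{itemize}
\item[$(a)$] If $1 \le w \le 3\sqrt{d}$, then the two largest of the numbers $N_i + h_i$ differ by at most $w$ with probability at most $C_0 w/\sqrt{D}$.
\item[$(b)$] Let $\pi_i$ be the probability that $i$ is the least index which maximises $N_i + h_i$, and let $a_j = D(p_1 - p_j) + h_1 - h_j$. If $a_j \ge 0$ for every $j \in I$, then
$$\pi_1 - \pi_j \; \ge \; c_0 \min\left\{ \frac{a_j}{\sqrt{D}}, 1 \right\} \,-\, C_0 d^{-1/4} \qquad \textup{for every } j \in I \setminus \{1\}.$$
\end{itemize}
\end{lemma}

\begin{proof}
By Hoeffding's inequality, with probability at least $1 - 2q\exp(-d^{1/3})$ we have $|N_i - Dp_i| \le d^{2/3}$ for every $i$. On this event, $N_j + h_j < N_1 + h_1 - 3\sqrt{d}$ for every $j \notin I$. In both parts we may therefore ignore the colours which are not contenders.

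If $i$ and $j$ are distinct contenders, then $N_i - N_j$ is a sum of $D$ independent bounded variables, each with variance $p_i + p_j - (p_i - p_j)^2 \ge 1/(2q)$. By the Berry--Esseen theorem, it lies in a given interval of length $2w$ with probability $O(w/\sqrt{D})$. This proves $(a)$.

For $(b)$, let $(G_i)_{i \in I}$ be independent standard Gaussians. The vector $(N_j - N_1)_{j \in I \setminus \{1\}}$ is a sum of $D$ independent, identically distributed, bounded vectors, whose covariance matrix has entries
$$p_1 + p_j \delta_{jl} - (p_j - p_1)(p_l - p_1) \; = \; p_1(1 + \delta_{jl}) + O(d^{-1/4}).$$
The main term is the covariance matrix of $\sqrt{p_1}\,(G_j - G_1)_{j \in I \setminus \{1\}}$, and its eigenvalues are at least $p_1 \ge 1/q$. By the multivariate Berry--Esseen theorem (see~\cite{Bentkus}), the probability that such a sum lies in any given convex set is within $O(D^{-1/2})$ of the corresponding Gaussian probability. Replacing the covariance matrix by its main term changes the Gaussian law by $O(d^{-1/4})$ in total variation. Hence $\pi_i = \Pi_i + O(d^{-1/4})$ for each $i \in I$, where $\Pi_i$ is the probability that $i$ maximises $G_i + z_i$ over $I$, and $z_i = (Dp_i + h_i)/\sqrt{Dp_1}$.

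By assumption, $z_1$ is the largest of the $z_i$. Fix $j \in I \setminus \{1\}$, and put $u = z_1 - z_j \ge a_j/\sqrt{D}$. Let $M$ be the maximum of $G_l + z_l$ over $l \in I \setminus \{1,j\}$, with $M = -\infty$ if there is no such $l$. Exchanging the roles of $G_1$ and $G_j$ in the definition of $\Pi_j$, we obtain
\begin{align*}
\Pi_1 - \Pi_j \; = \; & \Pr\big( G_1 + z_1 > \max\{G_j + z_j, M\} \big) \\
& - \; \Pr\big( G_1 + z_j > \max\{G_j + z_1, M\} \big).
\end{align*}
The second event is contained in the first. Moreover, the first occurs and the second does not whenever $0 \le G_1 \le 1$, $|G_j - G_1| < \min\{u,1\}$, and $G_l < 0$ for all other $l \in I$. This has probability at least $c_0 \min\{u,1\}$, for a suitable $c_0 = c_0(q) > 0$.
\end{proof}

We now fix our parameters. Set
$$c_1 = \frac{c_0}{4}, \qquad \kappa = 12C_0, \qquad \eta = \frac{c_1}{20\kappa}, \qquad S = \left\lceil \frac{3\eta}{c_1} \sqrt{D} \log d \right\rceil,$$
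and note that $\eta < 1/8$. Assume from now on that $\gamma \ge d^{-1/2-\eta}$. Let $t_s = s/D$ and $T = t_S$, and for $0 \le s < S$ call the interval $(t_s,t_{s+1}]$ \emph{step $s$}. A given clock rings in a given step with probability $\theta = 1 - e^{-1/D}$, and $1/2 \le D\theta \le 1$.

The \emph{ideal process} $\tilde\sigma$ has the same initial colours and clocks as $\sigma$, and is defined step by step. Let $\rho_i(s) = \Pr(\tilde\sigma_{t_s}(x) = i)$, which does not depend on $x$, and let
$$H_i(s) \; = \; D\big( \rho_i(s) - p_i \big)$$
be the expected change, by time $t_s$, in the number of neighbours of colour $i$. If the clock of $y$ rings during step $s$, then in the ideal process $y$ takes the least colour $i$ which maximises the \emph{score} $N_i(y) + H_i(s)$. Writing $\pi_i(s)$ for the probability that this colour is $i$, we have
\begin{equation}\label{recursion}
\rho_i(s+1) \; = \; \rho_i(s) + \theta\big( \pi_i(s) - \rho_i(s) \big).
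\end{equation}
In particular $|H_i(s)| \le s \le d^{3/5}$, so Lemma~\ref{gauss} applies with $h = H(s)$.

\begin{lemma}\label{amplify}
For every $j \ge 2$,
$$D\big( \rho_1(S) - \rho_j(S) \big) \; \ge \; \eta \sqrt{D} \log d.$$
\end{lemma}

\begin{proof}
Let $a_j(s) = D(\rho_1(s) - \rho_j(s))$. If $j \notin I$ then $a_j(S) \ge Dd^{-1/4} - 2S$, which is more than enough. For $j \in I \setminus \{1\}$ we claim that
\begin{equation}\label{gain}
a_j(s+1) \; \ge \; a_j(s) + c_1 \min\left\{ \frac{a_j(s)}{\sqrt{D}}, 1 \right\}.
\end{equation}
Suppose that this holds for all such $j$ at all earlier steps. Then $a_j(s) \ge a_j(0) \ge 2d^{1/2-\eta}$, so the minimum in~\eqref{gain} is at least $d^{-\eta}$. Also $a_j(s)/D \le d^{-1/4} + 2S/D \le 2d^{-1/4}$. By~\eqref{recursion},
$$a_j(s+1) - a_j(s) \; = \; D\theta \left( \pi_1(s) - \pi_j(s) - \frac{a_j(s)}{D} \right),$$
and so~\eqref{gain} follows from Lemma~\ref{gauss}$(b)$, since $d^{-1/4} = o(d^{-\eta})$.

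While $a_j(s) \le \sqrt{D}$, it is multiplied in each step by at least $\exp(c_1/(2\sqrt{D}))$. It therefore reaches $\sqrt{D}$ within $\lceil (2\eta/c_1)\sqrt{D}\log d \rceil$ steps. In each of the remaining steps, of which there are at least $(\eta/c_1)\sqrt{D}\log d - 1$, it increases by at least $c_1$.
\end{proof}

We shall allow the true neighbour counts to differ from the scores, during step $s$, by at most
$$b_s \; := \; d^{1/3} \exp\left( \frac{\kappa s}{\sqrt{D}} \right).$$
By our choice of $\eta$, we have $b_S \le 2d^{1/3 + 3/20} \le \sqrt{d}$. Call a ring at $y$ during step $s$ \emph{marginal} if the two largest scores $N_i(y) + H_i(s)$ differ by at most $2b_s$. Let $\tilde n_i(x,t)$ be the number of neighbours of $x$ which have colour $i$ in $\tilde\sigma_t$. Define $X$ to be the set of vertices $x$ for which at least one of the following holds:
\begin{itemize}
\item[$(i)$] $|\tilde n_i(x,t_s) - N_i(x) - H_i(s)| > d^{1/3}/8$ for some $i \in [q]$ and $s \le S$.
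\item[$(ii)$] More than $d^{1/3}/8$ neighbours of $x$ ring during a single step.
\item[$(iii)$] For some $s \le S$, more than $b_s/2$ neighbours of $x$ have a marginal ring by time $t_s$.
\item[$(iv)$] $|N_i(x) - Dp_i| > (\eta/8)\sqrt{D}\log d$ for some $i \in [q]$.
\end{itemize}

\begin{lemma}\label{rare}
$\Pr(x \in X) \le \exp\big( - \Omega( (\log d)^2 ) \big)$.
\end{lemma}

\begin{proof}
It is enough to prove the bound for each condition, colour and step separately. For $(iv)$ it is Hoeffding's inequality. For $(ii)$, the number of neighbours which ring in a given step is binomial with mean at most one, so the probability is at most $\exp(-\Omega(d^{1/3}))$.

For the other two conditions we use the following concentration inequality. Condition on $\sigma_0(x)$. For each $y \in \Gamma(x)$, let $Z_y \in [-1,1]$ be a function of the clock of $y$ and the initial colours on $\{y\} \cup \Gamma(y)$. Every vertex at distance $2$ from $x$ has at most two neighbours in $\Gamma(x)$, so each of the remaining independent variables affects at most two of the $Z_y$. Finner's generalisation of H\"older's inequality~\cite{Finner} states that in this situation $\Ex \prod_y f_y(Z_y) \le \prod_y \big( \Ex f_y(Z_y)^2 \big)^{1/2}$ for all non-negative functions $f_y$. Let $Z = \sum_y Z_y$ and $V \ge \sum_y \Ex Z_y^2$. Since $e^z \le 1 + z + z^2$ for $|z| \le 1$, we obtain $\Ex e^{\lambda(Z - \Ex Z)} \le e^{2\lambda^2 V}$ for $|\lambda| \le 1/2$. Taking $\lambda = \pm u/(4(V+u))$ gives
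\begin{equation}\label{bernstein}
\Pr\big( |Z - \Ex Z| \ge u \big) \; \le \; 2\exp\left( - \frac{u^2}{8(V+u)} \right).
\end{equation}
Here all probabilities and expectations are conditional on $\sigma_0(x)$. The conditioning has little effect on the scores at $y$: replacing the random colour $\sigma_0(x)$ by a fixed one changes each score by at most one.

For $(i)$, take $Z_y = \mathbf{1}[\tilde\sigma_{t_s}(y) = i] - \mathbf{1}[\sigma_0(y) = i]$. This vanishes unless $y$ has rung, so we may take $V = S$. Without the conditioning, $\Ex Z = H_i(s)$. The replacement just described can change the ideal choice at a ring only if the two largest scores differ by at most $2$. By Lemma~\ref{gauss}$(a)$, the conditional mean is therefore within $2C_0 S/\sqrt{D} = O(\log d)$ of $H_i(s)$. Applying~\eqref{bernstein} with $u = d^{1/3}/10$ gives the bound $\exp(-d^{1/7})$.

For $(iii)$, let $Z_y$ be the indicator that $y$ has a marginal ring by time $t_s$. By Lemma~\ref{gauss}$(a)$ with $w = 3b_r \ge 2b_r + 2$, we have
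$$\Ex Z \; \le \; \sum_{r = 0}^{s-1} D\theta \cdot \frac{3C_0 b_r}{\sqrt{D}} \; \le \; \frac{3C_0}{\kappa}\, b_s \; = \; \frac{b_s}{4}.$$
Applying~\eqref{bernstein} with $u = V = b_s/4$ gives the bound $2\exp(-d^{1/3}/64)$.
\end{proof}

\begin{lemma}\label{cert:small}
The set $X$ is an $(m,T)$-certificate, where $m = \lceil d^{1/3}/8 \rceil$.
\end{lemma}

\begin{proof}
Property (C1) holds because the ideal colour of a vertex depends only on its own clock and on the initial colours within distance one. Let $Y$ and $\cR$ be as in (C2). We first show that the two processes agree outside $Y$, except at marginal rings.

\medskip
\noindent\underline{Claim}: Let $(x,t) \in \cR$ with $x \notin Y$.
\begin{itemize}
\item[$(a)$] If $s \le S$ and $t_s < t$, then $|n_i(x,t_s) - N_i(x) - H_i(s)| \le 3b_s/4$ for every $i$.
\item[$(b)$] If $t \le T$ and the ring is not marginal, then $\sigma_t(x) = \tilde\sigma_t(x)$.
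\end{itemize}

\begin{proof}[Proof of claim]
We use induction over the rings of $\cR$, in order of time. All rings at neighbours of $x$ up to time $t_s$ belong to $\cR$. By part $(b)$ for these rings, a neighbour $y$ can have $\sigma_{t_s}(y) \ne \tilde\sigma_{t_s}(y)$ only if $y \in Y$, or if $y$ has had a marginal ring. There are at most $d^{1/3}/8$ neighbours of the first kind. Since $x \notin X$, conditions $(i)$ and $(iii)$ both fail, and so
$$|n_i(x,t_s) - N_i(x) - H_i(s)| \; \le \; \frac{d^{1/3}}{8} + \frac{b_s}{2} + \frac{d^{1/3}}{8} \; \le \; \frac{3b_s}{4}.$$
This proves $(a)$. Now suppose that $t$ lies in step $s$. Since condition $(ii)$ fails, each count $n_i$ changes by at most $d^{1/3}/8$ between times $t_s$ and $t$. At the ring it is therefore within $b_s$ of the score of colour $i$. If the ring is not marginal, then the colour with the highest score is the unique most common colour in $\Gamma(x)$, which proves $(b)$.
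\end{proof}

Now let $(x,t) \in \cR$ with $x \notin Y$ and $t > T$. We have $N_i(x) + H_i(S) = D\rho_i(S) + (N_i(x) - Dp_i)$. By part $(a)$ of the claim, Lemma~\ref{amplify}, and the failure of condition $(iv)$, it follows that
$$n_1(x,T) - n_j(x,T) \; \ge \; \frac{3\eta}{4} \sqrt{D}\log d \,-\, 2\sqrt{d} \; > \; 2m$$
for every $j \ge 2$. We finish with a second induction, over the rings of $\cR$ after time $T$. Between times $T$ and $t$, the neighbours of $x$ outside $Y$ can change only to colour $1$. The neighbours in $Y$ reduce $n_1 - n_j$ by less than $2m$ in total. Hence $x$ takes colour $1$ at time $t$.
\end{proof}

\section{From time $1$ to time $O(d^4)$}\label{late}

In this section we show that a sparse certificate makes most blocks monochromatic. Fix $\alpha \in (0,1)$, and set
$$k = \lceil 10/\alpha \rceil, \qquad \ell = k + 10, \qquad R = R(\alpha) = k + \ell.$$
We assume that $d$ is sufficiently large in terms of $\alpha$, and that $X$ is an $(m,T)$-certificate with
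\begin{equation}\label{hyp}
m \; \ge \; d^\alpha \qquad \textup{and} \qquad \Pr(x \in X) \; \le \; d^{-2R}.
\end{equation}
None of the estimates below depends on $q$.

Let $L = d^6$ and $t_* = 1 + (\ell+1)d^4$. Given a block $B$ of side $L$, let $B'$ be the set of vertices within $\ell_\infty$-distance $L/3$ of $B$, so that $|B'| \le (2L)^d$. A \emph{chain} is a sequence of rings with increasing times, in which consecutive rings occur at adjacent vertices. We say that $B$ is \emph{good} if the following three events occur:
\begin{itemize}
\item[(G1)] Every ball of radius $R$ with centre in $B'$ contains fewer than $d^9$ vertices of $X$.
\item[(G2)] Every clock in $B'$ rings in each of the intervals $\big( 1 + (i-1)d^4, \, 1 + id^4 \big]$, where $1 \le i \le \ell+1$.
\item[(G3)] No chain of $r = \lceil L/4 \rceil$ rings in $[0,t_*]$ ends at a vertex within distance $\ell$ of $B$.
\end{itemize}

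\begin{lemma}\label{good:likely}
Each block is good with the same probability, which is at least $1 - \exp(-d^4/2)$. For any finite family of blocks, no two of which touch, the events that they are good are independent.
\end{lemma}

\begin{proof}
If a ball of radius $R$ contains at least $d^9$ vertices of $X$, then we can greedily choose $d^4 \le d^9/(3d)^4$ of them with pairwise distances at least $5$. By (C1), the events that such vertices belong to $X$ are independent. For a given ball the probability is therefore at most
$$\big( (3d)^R \, d^{-2R} \big)^{d^4} \; \le \; e^{-d^4}.$$
A given clock is silent in a given interval of (G2) with probability $e^{-d^4}$. The expected number of chains forbidden by (G3) is at most
$$|B'| \, D^r \, \frac{t_*^{\,r}}{r!} \; \le \; |B'| \left( \frac{eDt_*}{r} \right)^r \; \le \; |B'| \, e^{-d^4}.$$
Since $|B'| = e^{O(d \log d)}$, the first assertion follows from the union bound and translation invariance.

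The chains in (G3) lie inside $B'$. Thus whether $B$ is good depends only on the initial colours and clocks within distance $R+2$ of $B'$. These regions are disjoint for blocks which do not touch.
\end{proof}

\begin{lemma}\label{good:clean}
Almost surely, every vertex of every good block has colour $1$ at time $t_*$.
\end{lemma}

\begin{proof}
Let $B$ be good. Run the process~\eqref{rising} from $X$ with $\mu = \lfloor m/(k+1) \rfloor$, and set $Y = X_k$.

We first show that every $x \in B' \setminus Y$ has fewer than $m$ neighbours in $Y$. If not, then $x \in X_{k+1} \setminus X_k$. For $i \ge 1$, a vertex of $X_{i+1} \setminus X_i$ has at least $(i+1)\mu$ neighbours in $X_i$ and fewer than $i\mu$ in $X_{i-1}$. It therefore has at least $\mu$ neighbours in $X_i \setminus X_{i-1}$. Also, a vertex of $X_1 \setminus X_0$ has at least $\mu$ neighbours in $X_0 = X$. We may thus apply Lemma~\ref{growth} to the sets
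$$\{x\}, \quad X_k \setminus X_{k-1}, \quad \ldots, \quad X_1 \setminus X_0, \quad X.$$
It shows that the number of vertices of $X$ at distance $k+1$ from $x$ is at least
$$\left( \frac{\mu}{2(k+1)} \right)^{k+1} \; \ge \; \left( \frac{d^\alpha}{4(k+1)^2} \right)^{k+1} \; \ge \; d^9,$$
which contradicts (G1).

Next, let $\cR$ be the set of rings in $[0,t_*]$ which are not the last ring of any chain that starts outside $B'$. (A single ring counts as a chain.) This set is complete, and all of its rings are at vertices of $B'$, so it is finite. By (G3), it contains every ring in $[0,t_*]$ within distance $\ell$ of $B$. Applying (C2), and recalling that $T \le 1$, we obtain the following statement.
\begin{itemize}
\item[$(*)$] If $y \notin Y$ is within distance $\ell$ of $B$, then every ring at $y$ in $(1,t_*]$ gives it colour~$1$.
\end{itemize}

Now suppose that $\sigma_{t_*}(x) \ne 1$ for some $x \in B$. For $0 \le j \le \ell$, let $A_j$ be the set of vertices within distance $j$ of $x$ which have a colour other than $1$ at some time in $[t_* - jd^4, t_*]$. Thus $A_0 = \{x\}$. Let $y \in A_j$, and consider the last ring at $y$ up to such a time. By (G2), this ring occurs after time $t_* - (j+1)d^4 \ge 1$, and it does not give $y$ colour $1$. By $(*)$, it follows that $y \in Y$. Moreover, at least $d$ neighbours of $y$ had a colour other than $1$ at the time of this ring, and if $j < \ell$ then they all belong to $A_{j+1}$.

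By Lemma~\ref{growth}, there are therefore at least $(d/2\ell)^\ell$ vertices of $Y$ at distance $\ell$ from $x$. On the other hand, every vertex of $Y$ is within distance $k$ of $X$. By (G1), there are at most $d^9 (3d)^k$ vertices of $Y$ within distance $\ell$ of $x$. Since $\ell = k + 10$, this is a contradiction for large $d$.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{finish}

We first combine the previous section with the two-colour theory.

\begin{prop}\label{criterion}
For every $\alpha \in (0,1)$ there exists $d_0$ such that the following holds for all $d \ge d_0$, all $q \ge 2$ and all initial densities. If there is an $(m,T)$-certificate satisfying~\eqref{hyp}, then the process almost surely fixates at colour $1$.
\end{prop}

\begin{proof}
At time $t_*$, start a two-colour process $\tau$ by giving colour $1$ to the good blocks and colour $2$ to the others. Drive it with the same rings and marks as $\sigma$. Its starting state is determined by the history up to time $t_*$, and so is independent of the later rings and marks. Since
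$$\exp\left( -\frac{d^4}{2} \right) \; < \; \eps_0 \big( 2d^6 \big)^{-d^2}$$
for large $d$, Lemma~\ref{good:likely} and Theorem~\ref{FSSthm} show that $\tau$ almost surely fixates at colour $1$. By Lemma~\ref{good:clean} we have $\{\tau_{t_*} = 1\} \subset \{\sigma_{t_*} = 1\}$, and by Lemma~\ref{compare} this inclusion persists. Hence $\sigma$ also fixates at colour $1$.
\end{proof}

It remains to check the hypothesis of the proposition in each case.

\begin{proof}[Proof of Theorem~\ref{many}]
The certificate of Lemma~\ref{cert:many} has $m \ge d^\alpha/4 \ge d^{\alpha/2}$ and
$$\Pr(x \in X) \; \le \; (5d+1) \, d^{-C^2/96}.$$
This is at most $d^{-2R(\alpha/2)}$ if $C$ is large enough, so Proposition~\ref{criterion} applies with $\alpha/2$ in place of $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
Let $\eta$ and $X$ be as in Section~\ref{early}. By Lemmas~\ref{rare} and~\ref{cert:small}, the set $X$ is a certificate which satisfies~\eqref{hyp} with $\alpha = 1/4$ when $d$ is large. Fixation follows from Proposition~\ref{criterion}. Under $\Pr_p$ with $p \ge 1/q$, the lead is
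$$\gamma \; = \; \frac{qp - 1}{q-1} \; \ge \; p - \frac{1}{q},$$
which gives the upper bound on $p_c(\Z^d,q)$. The lower bound was noted in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eps \in (0,1)$ and $q \le d^{1-\alpha}$, and suppose that $p \ge (1+\eps)/q$. Under $\Pr_p$ we have $\gamma \ge p - 1/q \ge \eps p/2$ and $p \ge d^{-1+\alpha}$. Therefore
$$\gamma \; \ge \; \frac{\eps}{2} \, d^{-1+\alpha} \qquad \textup{and} \qquad \frac{\gamma^2 d}{p} \; \ge \; \frac{\eps^2}{4} \, d^\alpha.$$
Once $d$ is large in terms of $\alpha$ and $\eps$, the hypothesis of Theorem~\ref{many} holds with $\alpha/2$ in place of $\alpha$, for all such $q$ and $p$. Hence $1 \le q \cdot p_c(\Z^d,q) \le 1 + \eps$, and the theorem follows.
\end{proof}

\end{document}
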